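# Hadamard's problem for generic spacetimes of more than four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hadamard's problem asks in which spacetimes a wave equation can propagate signals without tails. We solve it locally, in every even dimension $m\ge6$, for analytic spacetimes containing one generic null geodesic, along which the curvatures of a family of wave fronts satisfy no algebraic relation. No symmetry, field equation or special form of the metric is assumed. The answer is a single explicit family, depending on a matrix function of one variable, and for self-adjoint equations only plane waves survive. The same family results, in every dimension $m\ge5$, if Huygens' principle is replaced by the existence of spherical progressing waves of any finite order.

## 1. Introduction

A short pulse is usually followed by a tail, and the equations for which this does not happen have been sought since the work of Hadamard [1]. We consider

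$$\mathcal P\phi:=g^{ab}\nabla_a\nabla_b\phi+H^a\nabla_a\phi+K\phi=0 \tag{1.1}$$

on a spacetime of dimension $m=n+2$. Bombelli and Sonego [2] compared several ways of saying that (1.1) has no tails, among them Huygens' principle (HP) and, for $m=2$, the progressing wave property of order $N$ (PW$_N$). Two of the questions they left open concern us here. In which spacetimes can HP hold? And is there an $m$-dimensional version of PW$_N$ that is related to HP?

HP can hold only for even $m\ge4$. The known nontrivial examples come from three main sources [3,4]:

(i) special potentials in flat spacetime, from those of Stellmacher [5] to those of Calogero–Moser type [6];

(ii) symmetric spaces [7], to which we may add the non-self-adjoint equations of Czapor and McLenaghan on products of two surfaces [8];

(iii) plane waves, discovered by Günther [9], which depend on arbitrary functions.

Converse results are usually obtained by expanding the tail about the vertex of the light cone. For $m=4$ this has been done in vacuum [10] and for several Petrov types (see [4,11]). For $m\ge6$ the resulting conditions are of very high order, and we know of no classification that does not restrict the form of the metric in advance.

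We shall instead use the whole tail along a single null geodesic, or *ray*. Our one assumption is that some ray is *generic*, in a sense made precise in section 3. The answer is expressed by the equations

$$\mathcal P_\nu\phi:=G^{AB}(t)\,\partial_A\partial_B\phi-2\,(\xi^A\partial_A+\nu)\,\partial_t\phi=0 , \tag{1.2}$$

where $\xi\in\mathbb R^{n+1}\setminus\{0\}$, $\partial_A=\partial/\partial\xi^A$, and the symmetric matrix $G(t)$ is subject only to the requirement of hyperbolicity. Two equations are called *equivalent* if they differ by a change of coordinates and by multiplication of $\phi$ and of the equation by nonvanishing functions. This preserves HP, the conformal class of $g$, and the 2-form $dH$.

**Theorem 1.** *Let $m\ge5$, and let the spacetime be connected and analytic and contain a generic ray. Suppose that some equation (1.1) with analytic coefficients satisfies HP, or PW$_N$ for some $N$. Then, near each point of a dense open set, $g$ is conformal to the metric of (1.2). This holds also for systems, in which $H^a$ and $K$ are matrices.*

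**Theorem 2.** *If in addition the equation is scalar and satisfies HP, it is equivalent, near each point of a dense open set, to $(\mathcal P_\nu+K)\phi=0$ for some function $K$ and some $\nu\in\{1,\dots,m-2\}$. If $dH=0$, in particular if the equation is self-adjoint, then $g$ is there conformal to a plane wave.*

**Theorem 3.** *Conversely, for even $m\ge6$, every smooth $G$ and every $\nu\in\{1,\dots,m-2\}$, equation (1.2) satisfies HP wherever it is hyperbolic. For analytic $G$ and every $m$, $\mathcal P_1$ satisfies PW$_0$.*

The generic spacetimes that carry a tail-free equation are thus completely determined, locally on a dense open set. We do not determine the potential $K$, and we make no claim about $m=4$ or about spacetimes with no generic ray.

Section 2 discusses (1.2), section 3 contains the definitions, and section 4 proves Theorem 3. Theorem 1 occupies sections 5–7 and Theorem 2 section 8. The signature is $(-+\dots+)$. Unless otherwise stated, $A,B=0,\dots,n$ and $i,j=1,\dots,n$.

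## 2. The equations $\mathcal P_\nu$

The principal symbol of (1.2) is $G(k,k)-2(\xi\cdot k)k_t$. It is Lorentzian exactly when $G(t)$ is positive definite on the hyperplane $\xi\cdot k=0$. Such matrices, which we call admissible, form an open convex set. One checks that

$$\partial_A\mathcal P_\nu=\mathcal P_{\nu+1}\partial_A ,\qquad \mathcal P_\nu^*=\mathcal P_{n+1-\nu}, \tag{2.1}$$

the adjoint being taken with respect to $dt\,d\xi$.

Let $S_0(t)$ be a primitive of $G(t)$, and for constant $\pi\in\mathbb R^{n+1}$ put

$$S:=S_0(t)+\xi\xi^T,\qquad \ell:=\xi\cdot\pi,\qquad Z:=S(\pi,\pi)=S_0(\pi,\pi)+\ell^2 . \tag{2.2}$$

Then $dZ$ is null and $\mathcal P_1Z=0$. By (2.1), for every positive integer $\nu$ and every wave form $R$,

$$\partial_\ell^{\,\nu-1}R\bigl(S_0(\pi,\pi)+\ell^2\bigr) \tag{2.3}$$

solves (1.2). The rays tangent to $\nabla Z$ satisfy

$$\dot t=-2\ell^2,\qquad \dot\xi=2\ell\,G\pi-G(\pi,\pi)\,\xi,\qquad S_0\pi+\ell\xi={\rm const}. \tag{2.4}$$

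Suppose that $G$ has a constant null vector, say $G^{0A}=0$. In the coordinates $y^i=\xi^i/\xi^0$, $r=(\xi^0)^{-2}$, the substitution $\phi=r^{\nu/2}\psi$ turns (1.2) into Günther's plane wave equation

$$G^{ij}(t)\,\partial_{y^i}\partial_{y^j}\psi+4\,\partial_r\partial_t\psi=0 . \tag{2.5}$$

In general, write $H_\nu$ for the first order coefficient of $\mathcal P_\nu$, and put $\eta:=g(\partial_t,\cdot)$. Since $\mathcal P_{(n+1)/2}$ is self-adjoint,

$$dH_\nu=(n+1-2\nu)\,d\eta . \tag{2.6}$$

*If $d\eta=0$, then $G$ has a constant null vector.* Indeed, write $\eta=-d\ln F$. The definition of $\eta$ gives $\xi^A\partial_AF=F$ and $G^{AB}\partial_BF=\xi^A\partial_tF$. The two sides of the last equation are homogeneous in $\xi$ of degrees $0$ and $2$, so both vanish, and $\partial_BF$ is the required vector.

## 3. Definitions

All considerations are local. Let $\Gamma(x,y)$ be the squared geodesic distance. For even $m$, each of the retarded and advanced Green functions consists of terms $U_j\,\delta^{(j)}(\Gamma)$, $j\le n/2-1$, and of a smooth tail inside the light cone. The tail vanishes if its restriction to the cone does [1,3,12].

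**HP:** A wave equation satisfies *Huygens' principle* iff these tails vanish.

**PW$_N$:** A wave equation has the *progressing wave property of order $N$* iff, near each pair $(x,y)$ in a dense open set of null separated pairs, it has a solution in $x$ of the form

$$\sum_{i=0}^N U_i(x,y)\,\delta^{(i)}\bigl(\Gamma(x,y)\bigr), \tag{3.1}$$

with the $U_i$ analytic and $U_N\neq0$.

Integrating (3.1) over $y$ along a timelike curve, against an arbitrary function, gives a spherical progressing wave of order $N$. For $m=2$ this is the kind of wave studied in [2]. For analytic equations HP implies PW$_{n/2-1}$.

A *complete integral* is a function $Z(x,p)$, $p\in\mathbb R^n$, such that $dZ$ is null and $p$ parametrises regularly an open set of null directions at each $x$. Locally one always exists. Denoting $p$-derivatives by subscripts, we put

$$h:=(Z_{ij}),\qquad \gamma_{ij}:=g^{ab}\,\nabla_aZ_i\,\nabla_bZ_j ;$$

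the matrix $\gamma$ is positive definite. Differentiating the eikonal equation in $p$ shows that, along a ray with tangent $\nabla Z$,

$$Z={\rm const},\qquad Z_i={\rm const},\qquad \dot h=-\gamma . \tag{3.2}$$

Hence $(p,\,q_i=Z_i,\,z=Z)$ are coordinates on the space $\mathcal N$ of rays. Its contact form $\vartheta=dz-q_i\,dp^i$ pulls back to $d_xZ$. The rays through $x$ form a Legendrian submanifold, the *sky* of $x$ (see [13]).

The contact plane $E$ at a ray is the $2n$-dimensional space of Jacobi fields orthogonal to the ray, modulo those tangent to it. The tangent plane $L(s)\subset E$ to the sky of the point $x(s)$ consists of the fields vanishing at $s$, and is the graph of $h(s)$. This curve of Lagrangian planes is the one that describes the Penrose limit of the ray [14].

**Generic ray:** A ray is *generic* iff the $n(n+1)/2$ entries of $h(s)$ are algebraically independent functions of $s$.

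Equivalently, $L(s)$ is Zariski dense among the Lagrangian planes of $E$. The notion is therefore conformally invariant and independent of $Z$. The existence of a relation of given degree is expressed by the vanishing of a Wronskian. Thus, in a connected analytic spacetime with one generic ray, the generic rays form a residual set.

The metric of (1.2) has generic rays whenever the entries of $S_0(t)$ are algebraically independent. Indeed, by (2.4), $\xi$ is an algebraic function of $S_0\pi$, while $h$ is changed arbitrarily by adding to $S_0$ a form with $\pi$ in its kernel.

The last definition is an auxiliary one.

**QP:** A spacetime has the *quadratic phase property* near a point iff it has there a complete integral $Z=S(x)(\pi,\pi)$, where $\pi=(1,p)$ and $S$ is a real symmetric matrix.

## 4. Superposition of progressing waves, and HP for $\mathcal P_\nu$

We shall build waves on a light cone out of waves on the fronts $Z={\rm const}$, as Ward did for plane waves [15]. Let $R_\mu(\sigma)=\sigma_+^\mu/\mu!$, so that $R_{-j-1}=\delta^{(j)}$. The series $\sum_ja_j(x,p)R_{\mu+j}({\rm const}-Z)$ is a formal solution of (1.1) when the $a_j$ satisfy the usual transport equations. The first of these is

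$$2\nabla Z\cdot\nabla a_0+(\Box Z+H\cdot\nabla Z)\,a_0=0 . \tag{4.1}$$

We fix such amplitudes, with $a_0$ invertible.

Let $x\neq y$ lie on one ray. By (3.2), $\Phi:=Z(x,p)-Z(y,p)$ has a critical point in $p$ with value zero and with definite Hessian

$$\Delta:=h(x)-h(y).$$

Changing the sign of $Z$ if necessary, we take $\Delta>0$. The critical value $u(x,y)$ is defined for nearby pairs, and the light cone is $u=0$. For any functions $b_j(y,p)$, Laplace's method [16] gives a formal solution

$$\int\sum_{i,j}a_ib_j\,R_{\mu+i+j}(-\Phi)\,dp\;\sim\;\frac{(2\pi)^{n/2}}{\sqrt{\det\Delta}}\sum_kW_k\,R_{\mu+n/2+k}(-u), \tag{4.2}$$

where

$$\sum_kW_k\,\omega^{-k}=\exp\Bigl(\frac{(\Delta^{-1})^{ij}\partial_i\partial_j}{2\omega}\Bigr)\Bigl[e^{-\omega\Phi_3}\sum_{i,j}a_ib_j\,\omega^{-i-j}\Bigr]. \tag{4.3}$$

The right side is evaluated at the critical point, and $\Phi_3$ is the part of $\Phi$ of order three and higher there.

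Every solution having such an expansion on the cone agrees with (4.2), to any given order, for suitable $b_j$. Indeed, its leading coefficient and that of (4.2) obey the same transport equation, so they differ by a factor depending only on the generator $p$. We absorb this factor in $b_0$, subtract, and repeat. The solution (3.1) has no step function term, and so PW$_N$ implies

$$W_{N+1}(x,y)=0\qquad\hbox{for null separated }x,y, \tag{4.4}$$

with the $b_j$ analytic and $b_0\neq0$.

For the Green function $\mu=-n$, and $b_0$ is fixed by the behaviour at the vertex. At parameter distance $s$ from $y$ we have $\det\Delta\simeq|s|^n\det\gamma$ and $d\Gamma=2s\,du$. Since Hadamard's leading coefficient tends to a constant,

$$a_0(y,p)\,b_0(y,p)={\rm const}\cdot\sqrt{\det\gamma}. \tag{4.5}$$

The dual of $dZ\wedge dZ_1\wedge\dots\wedge dZ_n$ is $\pm\sqrt{\det\gamma}\,\nabla Z$. Wedging with $dt$ in the case (2.2) gives

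$$\sqrt{|g|}\,\sqrt{\det\gamma}={\rm const}\cdot|\ell|^{\,n-1}. \tag{4.6}$$

We can now prove Theorem 3. For $\mathcal P_1$ we may take $a_0=b_0=1$ and all other amplitudes zero. Then (4.2) has a single term, and $(\det\Delta)^{-1/2}\delta(u)$ is a solution. This is PW$_0$.

Now let $n$ be even and $1\le\nu\le n$. Near a ray with $\ell\ne0$, consider

$$\tilde{\mathcal G}(x,y):=\int\partial_\ell^{\,\nu-1}\partial_{\ell'}^{\,n-\nu}\,\delta(\Phi)\,dp , \tag{4.7}$$

where $\ell'$ is the value of $\ell$ at $y$ and the integral extends over a neighbourhood of the critical point. By (2.1) and (2.3), it solves (1.2) in $x$ and the adjoint equation in $y$.

The integrand is a sum of terms $\delta^{(n-1-r)}(\Phi)$, multiplied by polynomials in $p$ of degree at most $n-1-2r$. Since $\Phi$ is quadratic, each term integrates exactly to multiples of $R_{-n/2+r+i}(-u)$, with $2i\le n-1-2r$. As $n$ is even, all these indices are negative. Thus $\tilde{\mathcal G}$ is supported on the cone.

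Let $\mathcal G$ be the retarded or advanced Green function with respect to $dt\,d\xi$. By (4.5) and (4.6), $\mathcal G$ and $c\,\tilde{\mathcal G}$ have the same leading term, for a universal constant $c$. We show that they agree to all orders. Suppose that, for all $G$ and all such rays, their difference is of order $R_{-n/2+r}(-u)$, with $r\ge1$. Let $c_r$ be its leading coefficient divided by that of $\tilde{\mathcal G}$. By the transport equations in $x$ and in $y$, $c_r$ is constant along the ray. It can therefore be computed from the germ of $G$ at any one time.

Take two nearby times $t_0,t_1$ on the ray. We can replace the germ of $G$ at $t_0$ by any other admissible germ, while keeping both the germ at $t_1$ and $\int_{t_0}^{t_1}G\,dt$ fixed. It suffices to make the change in a very short interval, and to compensate by a small change elsewhere. By (2.4), the ray still joins the same two points. Hence $c_r$ does not depend on $G$, and is a function of $\xi$ and $p$.

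This function is constant along (2.4) for every $G$. The velocities $\dot\xi$ fill an open set as $G$ varies, so $c_r$ does not depend on $\xi$ either. Finally, the scaling $\xi\to\lambda\xi$, $G\to\lambda^2G$ preserves (1.2) and multiplies $u$ by $\lambda^2$, hence $c_r$ by $\lambda^{-2r}$. Therefore $c_r=0$.

It follows that the tail vanishes on a dense set of generators of each cone. This proves Theorem 3.

## 5. Relationship between PW$_N$ and QP

We now show that PW$_N$ implies QP when there is a generic ray. The idea is that $W_{N+1}$ has a pole at conjugate points, where $\det\Delta=0$, and that the leading coefficient of this pole must vanish. There are no conjugate points in a small region, but they appear when (4.4) is extended algebraically.

Fix a generic ray, and normalise the amplitudes by their values $a_0$ and $b_0$ on it. (For a system we multiply by $a_0^{-1}$ and divide by a nonzero component of $b_0$.) Collect into a vector $\alpha(s)$ the matrix $h(s)$ and the finitely many other derivatives of $Z$, $a_j$ and $b_j$ that enter $W_{N+1}$. Let $X$ be the complex Zariski closure of the curve $\alpha(s)$. It is irreducible, because the curve is analytic, and the projection $h$ from $X$ to the symmetric matrices is dominant, because the ray is generic.

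With $k=N+1$, the expression $(\det\Delta)^{3k}W_k$ is a polynomial in the pair $(\alpha,\alpha')$. By (4.4) and analyticity it vanishes for all pairs of points of the curve, and hence on $X\times X$.

Call a pair in $X\times X$ *conjugate along $v$* if $h-h'$ has rank $n-1$ and kernel $\mathbb Cv$. At such a pair the adjugate of $\Delta$ is a nonzero multiple of $v\otimes v$, and only the terms of (4.3) with $3k$ factors $\Delta^{-1}$ survive. These come from the $2k$-th power of the cubic part of $\Phi$. Writing $C(v):=Z_{ijl}v^iv^jv^l$, they sum to a nonzero multiple of $(C(v)-C'(v))^{2k}$. Therefore

$$C(v)=C'(v)\qquad\hbox{for every pair conjugate along }v. \tag{5.1}$$

We state the consequence in a form that will also serve in section 8.

**Lemma 1.** *Let $Q^{(1)},\dots,Q^{(r)}$ be regular maps from $X$ to spaces of homogeneous forms on $\mathbb C^n$. Suppose that, for every pair conjugate along $v$, at least one of them takes equal values on $v$. Then for one of them there is a fixed form $c$ on $\mathbb C^{2n}$ such that $Q(v)=c(v,hv)$ throughout $X$.*

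To prove this, let $X^\circ$ be the set of smooth points of $X$ at which $h$ is a submersion. Consider triples $(\alpha,\dot\alpha,v)$, with $\dot\alpha$ tangent to $X^\circ$ at $\alpha$ and $\dot h\,v=0$. They form a vector bundle over $X^\circ\times\mathbb P^{n-1}$, which is irreducible. For a general triple $\dot h$ has rank $n-1$, and there is a curve in $X$ with velocity $\dot\alpha$ lying over the line $h+\tau\dot h$. Any two of its points are conjugate along $v$, so one of the derivatives $\dot Q^{(i)}(v)$ vanishes. By irreducibility, a single $Q$ has $\dot Q(v)=0$ for all triples.

Taking $\dot h=0$ shows that $Q$ is locally a function of $h$. On a small ball of matrices, $Q(v)$ then depends only on $(v,hv)$. This defines a homogeneous holomorphic function $c$ on a neighbourhood of $L\setminus\{0\}$ in $\mathbb C^{2n}$, where $L$ is the graph of the centre of the ball. Its derivatives of order higher than its degree restrict to holomorphic functions of negative degree on $L\setminus\{0\}$, and these vanish since $n\ge2$. So $c$ is a polynomial. The identity $Q(v)=c(v,hv)$ holds on an open subset of $X$, hence on $X$. This proves the lemma.

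By (5.1), each generic ray thus carries a cubic form $c$ on $E$ such that

$$Z_{ijl}\,v^iv^jv^l=c(v,hv) \tag{5.2}$$

at all points of the ray. By genericity $c$ is unique, hence real, and it is determined by finitely many $s$-derivatives of (5.2). The same linear equations define an analytic field $c$ on a neighbourhood in $\mathcal N$. Since generic rays are dense, (5.2) holds for all nearby skies.

Use the frame $X_i=\partial_{p^i}+q_i\partial_z$, $X^i=\partial_{q_i}$ of the contact planes, together with $T=\partial_z$. Define a connection on $\mathcal N$ by requiring that $T$ be parallel, that the frame be parallel along $T$, and that

$$d\vartheta(w,\nabla_uv)=-c(u,v,w)$$

for frame fields $u,v,w$, with $\nabla_uv$ in the contact plane. This connection preserves $\vartheta$ and $d\vartheta$, and its torsion is $d\vartheta\otimes T$. Its geodesics tangent to the contact planes therefore form a contact projective structure with vanishing contact torsion, in the sense of Fox [17]. The sky of $x$ is spanned by $X_i+h_{ij}X^j$, and (5.2) says precisely that it is totally geodesic.

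We use the following result of [17]. In dimension at least five, such a structure is locally isomorphic to $\mathbb{RP}^{2n+1}$, with its contact lines, iff its contact Weyl tensor $\mathcal W$ vanishes. The tensor $\mathcal W$ is the trace-free part of the curvature, restricted to $E$ and with all indices lowered. It differs from the curvature by terms containing a factor $d\vartheta$. It is skew in its first two indices and symmetric in its last two, and it obeys the cyclic identity. Such trace-free tensors form an irreducible representation of the symplectic group.

The curvature vanishes when all four arguments are tangent to a totally geodesic Legendrian submanifold. So $\mathcal W$ vanishes on each $L(s)$ and, at a generic ray, on every Lagrangian plane. The tensors with this property form an invariant subspace. It is a proper subspace, since it does not contain $(dp^1\wedge dp^2)\otimes dp^1\otimes dp^1$. Hence $\mathcal W=0$ at generic rays, and everywhere by continuity.

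We may thus identify a piece of $\mathcal N$ with a piece of $\mathbb{RP}^{2n+1}$, in such a way that the skies become linear. In a suitable symplectic basis, the sky of $x$ is part of the projectivised graph $\Lambda_x$ of a symmetric matrix $S(x)$. The point $[\pi,\varrho]$, with $\pi=(1,p)$, has contact coordinates $z=\pi\cdot\varrho$ and $q_i=2\varrho_i$. The corresponding complete integral is $S(\pi,\pi)$, and this is QP.

## 6. Quadratic maps onto the light cone

Assume QP and the existence of a generic ray. At each point,

$$\kappa(\pi):=dS(\pi,\pi)$$

is a quadratic map from $\mathbb R^{n+1}$ to the null covectors, and it is an immersion at some $\pi$. Maps of this kind are related to the Hurwitz problem on sums of squares, and there are many of them [18]. We shall show that genericity leaves only two types. Throughout, we shrink the domain whenever a proper analytic subset has to be avoided.

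First, $w\cdot\kappa$ is a definite form for every timelike vector $w$. The other components of $\kappa$, in an orthonormal frame containing $w$, are bounded by its absolute value. If it were indefinite they would all be multiples of it, and if it had a kernel they would share that kernel. Either alternative contradicts the immersion property. Consequently $\kappa$ has no real zeros other than $\pi=0$, and $w\cdot\kappa$ is semidefinite for null $w$.

Now complexify on a small ball $B\subset\mathbb C^m$, and let $Q_x$ be the $n$-dimensional quadric of null directions. The map $\kappa:\mathbb P^n\dashrightarrow Q_x$ is birational. Indeed, for general $\pi$ and $k=\kappa(\pi)$, the quadratic form $g^{-1}(k,\kappa(\cdot))$ has kernel exactly $\mathbb C\pi$, by (3.2). Let $\psi$ be the inverse map. We say that a divisor is *contracted* if its image has codimension at least two.

**Lemma 2.** *Every prime divisor of $Q_x$ contracted by $\psi$ is a hyperplane section. The corresponding hyperplanes of $T_xB$ form an integrable distribution.*

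The proof uses the method of Siegel and Andreotti [19]. Let

$$\Psi(x,k):=[\psi(k),\,S(x)\psi(k)]\in\mathbb P^{2n+1}.$$

This meromorphic map is constant along complex rays. It pulls the contact form back to $\kappa(\psi(k))$, which is a multiple of $k$. The factor vanishes exactly on the contracted divisors. Their union is therefore invariant under the geodesic flow, wherever $\Psi$ is holomorphic.

Let $\mathcal D$ be one of its components. After shrinking $B$, we may assume that its fibres $D_x$ are irreducible. We may also assume that it has a resolution $\tilde{\mathcal D}\to B$ which is a proper submersion with connected fibres, and on which $\Psi$ is holomorphic. The contact form pulls back to zero on $\tilde{\mathcal D}$, so $\Psi$ has rank at most $n$ there.

For a homogeneous polynomial $F$ of degree $j$ and a set $W\subset B$, let $\|F\|_W$ be the supremum of $|F|$ on the unit vectors representing $\Psi(\tilde{\mathcal D}|_W)$. Let $\mathcal U\subset\tilde{\mathcal D}$ be an open set meeting the fibre over $x$. Applying the three circles theorem along a finite chain of balls in the compact connected fibres gives

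$$\|F\|_W\le C^j\sup_{\mathcal U}|F| \tag{6.1}$$

for some neighbourhood $W$ of $x$. Here and below, constants are independent of $F$ and $j$.

Call two points of $B$ equivalent if, for every neighbourhood $W$ of either one, the other has a neighbourhood $W'$ with $\|F\|_{W'}\le C^j\|F\|_W$. By (6.1) and the constancy of $\Psi$ along rays, the points of a short general ray in $\mathcal D$ are equivalent. Choose a submanifold $\mathcal O$ of maximal dimension contained in one class. It must be tangent to all the directions in $D_x$, since otherwise these rays would enlarge it.

Suppose the lemma fails. Then either $D_x$ spans the tangent space, or it spans a hyperplane field which we may take to be nowhere integrable. In both cases $\mathcal O$ is open.

Take a point over $\mathcal O$ at which $\Psi$ has maximal rank. Take concentric polydiscs $\mathcal U'\subset\mathcal U$ about it, with radii in the ratio $1:2$, lying over a compact set $W\subset\mathcal O$. By (6.1) and equivalence, $\|F\|_W\le C^j\sup_{\mathcal U'}|F|$. If $F$ vanishes to order $r$ at the centre, Schwarz's lemma gives

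$$\|F\|_W\le C_1^{\,j}\,2^{-r}\,\|F\|_W .$$

So $F$ vanishes on $\Psi(\tilde{\mathcal D})$ as soon as $r$ exceeds a fixed multiple of $j$. Since $\Psi$ has rank at most $n$, this imposes only $O(j^n)$ linear conditions on $F$. The Zariski closure $\mathcal A$ of $\Psi(\tilde{\mathcal D})$ therefore has dimension at most $n$. It is irreducible, and it meets $\mathbb P(\Lambda_x)$ for every $x$.

Choose a generic ray whose point $o\in\mathbb P^{2n+1}$ satisfies $o\notin\mathcal A$ and $\mathcal A\not\subset o^\perp$. Then $E=o^\perp/o$ and $L(s)=\Lambda_{x(s)}/o$. Each $L(s)$ meets the image of $\mathcal A\cap o^\perp$ in $\mathbb P(E)$, which has dimension at most $n-1$. But the Lagrangian planes containing a given vector have codimension $n$. So the $L(s)$ lie in a proper subvariety, contrary to genericity. This proves Lemma 2.

Now fix a real point. Let the divisors contracted by $\psi$ be $D_i=\{w_i\cdot k=0\}$, and put $\kappa_i:=w_i\cdot\kappa$. Let $\lambda_j$ be the irreducible forms whose zero sets are contracted by $\kappa$. Outside subsets of codimension two, $\kappa$ identifies

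$$\mathbb P^n\setminus\textstyle\bigcup\{\lambda_j=0\}\qquad\hbox{with}\qquad Q\setminus\bigcup D_i .$$

These two varieties thus have the same class group and the same invertible functions.

For $n\ge3$ the class group of $Q$ is generated by the hyperplane section, which pulls back to twice the generator on $\mathbb P^n$. Hence there is at least one $D_i$. Both class groups then vanish, so the degrees of the $\lambda_j$ have greatest common divisor one.

Each $\kappa_i$ is a product of the $\lambda_j$, since a component of $\kappa_i=0$ that was not contracted would map birationally onto $D_i$. Comparing invertible functions, we see that the $\kappa_i$ freely generate, modulo constants, the Laurent monomials of even degree in the $\lambda_j$. In particular every $\lambda_j$ has degree one or two, and some are linear.

Form a graph whose vertices are the linear $\lambda_j$ and whose edges are the $\kappa_i$ that are products of two of them, loops being allowed. The edges freely generate the even monomials in the vertices. The graph is therefore connected and has as many edges as vertices, so it has exactly one cycle. This cycle has odd length, because an even cycle would give a relation.

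Complex conjugation permutes the edges of the cycle and must fix one of them. We obtain a real vector $w$ such that $w\cdot\kappa$ has rank one or two and $\{w\cdot k=0\}$ is contracted. If $w$ were spacelike, this divisor would have a Zariski dense set of real points, and $\psi$ would map them to real zeros of $\kappa$. If $w$ were timelike, $w\cdot\kappa$ would be definite. So $w$ is null.

In a null frame we can then write $\kappa=(w\cdot\kappa,\,F,\,F_*)$, with $F\in\mathbb R^n$ and $|F|^2=(w\cdot\kappa)F_*$. There are two cases.

(a) If $w\cdot\kappa=\ell^2$, then $F$ vanishes where $\ell$ does. Hence

$$\kappa=(\ell^2,\ \ell y,\ |y|^2), \tag{6.2}$$

where $(\ell,y^1,\dots,y^n)$ are linear coordinates. This is stereographic projection.

(b) Otherwise $w\cdot\kappa=x\bar x$, for a complex linear form $x$. Then $F$ vanishes where $x=\bar x=0$, and on the complex hyperplane $\bar x=0$ it equals $xz$, with $z$ linear and $z\cdot z=0$. Thus $z$ takes values in an isotropic subspace $I\subset\mathbb C^n$. Extending $z$ with values in $I$, we have $F=xz+\bar x\bar z+x\bar x\,e$, and a null rotation removes the constant vector $e$.

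Since $\kappa$ has open image in the cone, $I\oplus\bar I=\mathbb C^n$. So $n=2d$ with $d\ge2$, and $(x,z)$ embeds $\mathbb R^{n+1}$ as a real hyperplane of $\mathbb C^{d+1}$. A further null rotation adds a multiple of $\bar x$ to $z$. Combining this with a unitary transformation, we can make the last component $y:=z_d$ real. The components of $\kappa$ then span the same space as

$$x\bar x,\quad xy,\quad \bar xy,\quad xz_i,\quad \bar x\bar z_i,\quad y^2+\textstyle\sum z_i\bar z_i\qquad(1\le i<d). \tag{6.3}$$

The inverse map is given by $x/y=x\bar x/\bar xy$, $z_i/y=xz_i/xy$ and their conjugates. It contracts the three hyperplane sections on which the first three entries of (6.3) vanish.

## 7. Relationship between QP and the equations $\mathcal P_\nu$

We now show that (a) leads to the metric of (1.2), while (b) is incompatible with genericity. Choose a frame $e_A$ of $\Lambda_x$, and complete it to a symplectic frame $(e_A,f^A)$. Write

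$$de_A=\omega_A{}^Be_B+\sigma_{AB}f^B .$$

Here $\sigma$ is $dS$ expressed in this frame, and $d^2e_A=0$ gives

$$d\sigma_{AB}=\omega_A{}^C\wedge\sigma_{CB}+\omega_B{}^C\wedge\sigma_{CA}. \tag{7.1}$$

Replacing $f^A$ by $f^A+\Upsilon^{AB}e_B$, with $\Upsilon$ symmetric, subtracts $\sigma_{AC}\Upsilon^{CB}$ from $\omega_A{}^B$.

In case (a) we have $\sigma_{ij}=\delta_{ij}\theta$, and $\theta$, $\sigma_{0i}$, $\sigma_{00}$ form a coframe. Modulo $\theta$, (7.1) gives

$$\omega_i{}^0\wedge\sigma_{0j}+\omega_j{}^0\wedge\sigma_{0i}\equiv\delta_{ij}\,d\theta .$$

As $n\ge3$, the equations with $i\ne j$ imply $\omega_i{}^0\equiv\alpha\,\sigma_{0i}$, with $\alpha$ independent of $i$. Those with $i=j$ then give $d\theta\equiv0$. So $\theta$ is proportional to some $dt$, and $\Upsilon^{00}$ removes $\alpha$.

Put $\Lambda^*:={\rm span}(e_i,f^0)$. On a leaf $t={\rm const}$, the $de_i$ take values in $\Lambda^*$, and $d^2e_i=0$ gives $\sigma_{0i}\wedge df^0\equiv0$ modulo $\Lambda^*$ for every $i$. Hence $df^0$ also takes values in $\Lambda^*$, and the Lagrangian subspace $\Lambda^*$ depends only on $t$. It meets $\Lambda_x$ in a hyperplane.

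In a symplectic basis in which both subspaces are graphs, we have $S=S_0(t)\pm\xi\xi^T$, and the sign can be absorbed in $S$. Since $S$ is an immersion, $(t,\xi)$ are coordinates. The null covectors are the $dS(\pi,\pi)$, so the conformal structure is that of (1.2), with $G=dS_0/dt$.

In case (b) use the indices $+,-,0,i,\bar\imath$ for $x,\bar x,y,z_i,\bar z_i$, with $1\le i<d$. The nonzero components of $\sigma$ are

$$\sigma_{+-}=\chi,\quad \sigma_{+0}=\zeta,\quad \sigma_{+i}=\zeta_i,\quad \sigma_{00}=\theta,\quad \sigma_{i\bar\jmath}=\delta_{ij}\theta$$

and their conjugates. The forms $\chi,\theta,\zeta,\bar\zeta,\zeta_i,\bar\zeta_i$ are a coframe. By Lemma 2, each of $\theta$, $\zeta$ and $\bar\zeta$ is integrable.

The $(++)$ component of (7.1) is $\omega_+{}^-\wedge\chi+\omega_+{}^0\wedge\zeta+\omega_+{}^i\wedge\zeta_i=0$. By Cartan's lemma we can choose $\Upsilon$ so that

$$\omega_+{}^-=\omega_+{}^i=0,\qquad \omega_+{}^0\equiv0\pmod\zeta ,$$

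together with the conjugate relations. (The two normalisations share only $\Upsilon^{00}$, which is not needed.) The components $(+\bar\imath)$, $(\bar\imath\bar\jmath)$ and $(0\bar\imath)$, and the integrability of $\zeta$, now read

$$\omega_{\bar\imath}{}^-\wedge\chi+\omega_{\bar\imath}{}^0\wedge\zeta+\omega_{\bar\imath}{}^j\wedge\zeta_j=0, \tag{7.2}$$

$$\omega_{\bar\imath}{}^-\wedge\bar\zeta_j+\omega_{\bar\imath}{}^j\wedge\theta+(i\leftrightarrow j)=0, \tag{7.3}$$

$$\omega_0{}^-\wedge\bar\zeta_i+(\omega_0{}^i+\omega_{\bar\imath}{}^0)\wedge\theta+\omega_{\bar\imath}{}^+\wedge\zeta+\omega_{\bar\imath}{}^-\wedge\bar\zeta=0, \tag{7.4}$$

$$\omega_0{}^-\wedge\chi+\omega_0{}^i\wedge\zeta_i\equiv0\pmod\zeta . \tag{7.5}$$

Equations (7.2) and (7.3) give $\omega_{\bar\imath}{}^-=0$, $\omega_{\bar\imath}{}^j=c_{ij}\zeta$, and $\omega_{\bar\imath}{}^0\equiv c_{ij}\zeta_j$ modulo $\zeta$, with $c_{ij}$ skew. Equations (7.4) and (7.5) then give $\omega_0{}^-\equiv0$ and $\omega_0{}^i\equiv-c_{ij}\zeta_j$ modulo $\zeta$, with $c_{ij}$ symmetric. Hence $c_{ij}=0$.

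Writing $\omega_0{}^-=\alpha\zeta$, we obtain from (7.4) that $\omega_{\bar\imath}{}^+\equiv\alpha\bar\zeta_i+\beta_i\zeta$ modulo $\theta$. The $(i\bar\jmath)$ component of (7.1), with $d\theta\equiv0$, shows that $\beta_i=0$ and that $\alpha$ is real. We remove $\alpha$ by means of $\Upsilon^{+-}$.

Define

$$\mathcal K:={\rm span}(e_+,e_{\bar\imath},f^-,f^i),\qquad \Lambda^*:={\rm span}(e_0,e_i,e_{\bar\imath},f^+,f^-).$$

On a leaf $\zeta=0$ we have, modulo $e_+$ and the $e_{\bar\jmath}$,

$$de_+\equiv\chi f^-+\zeta_if^i,\qquad de_{\bar\imath}\equiv\bar\zeta_if^-+\theta f^i .$$

Differentiate once more. Modulo $\mathcal K$, the first relation makes $df^-$ and $df^i$ combinations of $\chi$ and the $\zeta_j$. The second makes them combinations of $\theta$ and the $\bar\zeta_j$. So they vanish modulo $\mathcal K$, and $\mathcal K$ is constant on the leaf.

In the same way, on a leaf $\theta=0$ and modulo $e_0,e_j,e_{\bar\jmath}$, we have

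$$de_0\equiv\zeta f^++\bar\zeta f^-,\qquad de_i\equiv\zeta_if^+,\qquad de_{\bar\imath}\equiv\bar\zeta_if^- ,$$

and therefore $\Lambda^*$ is constant there.

Every nearby leaf $\theta=0$ meets one fixed leaf $\zeta=\bar\zeta=0$, on which $\mathcal K$ and $\bar{\mathcal K}$ are constant. These two subspaces are isotropic, of dimension $2d$, and dual to each other. Thus each $\Lambda^*$ is the sum of a $d$-dimensional subspace of this fixed $\mathcal K$, its annihilator in $\bar{\mathcal K}$, and a line in the plane $(\mathcal K\oplus\bar{\mathcal K})^\perp$. Such subspaces form a variety of dimension $d^2+1$.

Take a ray with $x\neq0$, so that its point $o$ is not in $\Lambda^*$. The plane $L(s)$ meets the Lagrangian plane $\Lambda^*\cap o^\perp$ of $E$ in dimension at least $n-1$. For each $\Lambda^*$ this leaves an $n$-dimensional family of planes. The curve $L(s)$ therefore lies in a variety of dimension at most

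$$d^2+1+2d\;<\;2d^2+d=n(n+1)/2 .$$

This contradicts genericity, and so case (b) does not occur.

The arguments of sections 5–7 can be started in any open set. This completes the proof of Theorem 1.

## 8. The first order term

Let (1.1) now be a scalar equation satisfying HP, with a generic ray and with the principal part of (1.2). We use the complete integral (2.2). Then $\Phi_3=0$, and (4.4) holds with $N+1=n/2$. Modulo $\det\Delta$, the polynomial $(\det\Delta)^{n/2}W_{n/2}$ is a constant multiple of

$$\bigl(({\rm adj}\,\Delta)^{ij}\partial_i\partial_j\bigr)^{n/2}\bigl[a_0(x,p)\,b_0(y,p)\bigr]. \tag{8.1}$$

We also need the derivatives of this identity. The null separated pairs are given by $(S(x)-S(y))\pi=0$. Keep $x$ fixed and move $p$ with velocity $({\rm adj}\,\Delta)\,e$, where $e$ is a constant vector. The point $y$ must then move in such a way that

$$\dot S(y)\,\pi=\det\Delta\;(-p\cdot e,\;e),$$

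so its velocity can be taken to be $\det\Delta$ times an analytic function of $(y,p)$. Modulo $\det\Delta$, this vector field annihilates $\Delta$ and acts on the amplitudes as $({\rm adj}\,\Delta)\,e\cdot\partial_p$.

Apply it repeatedly, and include in $X$ the finitely many further functions that arise. At a pair conjugate along $v$ we obtain

$$(v\cdot\partial_p)^r\,(a_0b_0')=0,\qquad n\le r\le2n-2 . \tag{8.2}$$

Let $A(\tau)$ and $B(\tau)$ be the Taylor series of $a_0$ and $b_0$ along $p+\tau v$, normalised to begin with $1$ and taken modulo $\tau^{2n-1}$. By (4.5) and (4.6),

$$AB=(1+\lambda\tau)^{n-1},\qquad \lambda:=v\cdot\partial_p\ln|\ell| .$$

By (8.2), both $AB'$ and $A'B$ are polynomials of degree at most $n-1$. Their product is therefore exactly $(1+\lambda\tau)^{n-1}(1+\lambda'\tau)^{n-1}$, and so

$$AB'=(1+\lambda\tau)^j(1+\lambda'\tau)^{n-1-j}$$

for some $j\in\{0,\dots,n-1\}$. The terms linear in $\tau$ show that $v\cdot\partial_p\ln|a_0/\ell^j|$ has the same value at the two points of the pair. By Lemma 1 there is a single $j$ for which, all along the ray, $\partial_p\ln|a_0/\ell^j|$ is the restriction to $L(s)$ of a fixed linear form $c$ on $E$.

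Put $\nu=j+1$ and $\Theta:=H-H_\nu$. By (2.3), $\ell^j$ satisfies the transport equation (4.1) of $\mathcal P_\nu$. Hence the 1-form

$$\beta:=d\ln|a_0/\ell^j|+\tfrac12\Theta ,$$

on the space of pairs $(x,p)$, annihilates the tangent $k$ to the rays. For a Jacobi field $J\in E$ it follows that

$$\frac{d}{ds}\,\beta(J)=\tfrac12\,d\Theta(k,J).$$

Since $\beta-c$ vanishes on $L(s)$, we can write $\beta(J)=c(J)+g(w(s),J(s))$, with $w$ orthogonal to $k$. Differentiating gives

$$g(\dot w,J)+g(w,\dot J)=\tfrac12\,d\Theta(k,J).$$

At any point, $J$ and $\dot J$ are arbitrary vectors orthogonal to $k$, modulo $k$. So $w$ is proportional to $k$, and $d\Theta(k,J)=0$.

There are finitely many values of $\nu$, and generic rays are dense. By analyticity, one value works for all rays. Every null vector is then an eigenvector of $d\Theta$, which forces $d\Theta=0$. Rescaling $\phi$ brings the equation to the form $(\mathcal P_\nu+K)\phi=0$.

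If $dH=0$, then (2.6) gives $(n+1-2\nu)\,d\eta=0$. Since $n$ is even, $d\eta=0$, and by section 2 the metric is conformal to a plane wave. This proves Theorem 2.

Since plane waves carry the self-adjoint equation (2.5), the same argument shows that the family (1.2) is strictly larger than that of plane waves. If there is a generic ray and $G$ has no constant null vector, its metric is not conformal to a plane wave.

## 9. Conclusions and open questions

For analytic spacetimes with a generic ray and $m\ge5$, we have found that three properties are locally equivalent on a dense open set:

- carrying an equation with PW$_N$, for some $N$;
- being conformal to the metric of (1.2);
- if $m$ is even, carrying an equation that satisfies HP.

This answers, for such spacetimes, both of the questions taken from [2]. In particular, the conformally invariant wave equation is tail-free on them only if they are conformal to plane waves. The mechanism is the same in all dimensions: a wave can remain sharp only if the cubic term of its front vanishes at caustics, and along a generic ray this determines the geometry.

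Several problems remain.

(i) Which tail-free equations have no generic ray? Flat spacetime is in this class, and so are the symmetric spaces of [7]. Equation (5.1) still holds, but the proof of Lemma 1 requires $h$ to be dominant.

(ii) Which potentials $K$ are allowed in Theorem 2? We have shown only that $K=0$ is one of them.

(iii) What happens for $m=4$? Section 5 applies, but section 6 does not, because the quadric of null directions is then a product of two lines.

(iv) Theorem 1 covers vector and tensor wave equations. It does not directly cover gauge fields for which only the field strength is required to be free of tails.

## References

[1] Hadamard J 1923 *Lectures on Cauchy's Problem in Linear Partial Differential Equations* (New Haven: Yale University Press)

[2] Bombelli L and Sonego S 1994 Relationships between various characterisations of wave tails *J. Phys. A: Math. Gen.* **27** 7177 (arXiv:math-ph/0002026)

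[3] Günther P 1988 *Huygens' Principle and Hyperbolic Equations* (Boston: Academic Press)

[4] Belger M, Schimming R and Wünsch V 1997 A survey on Huygens' principle *Z. Anal. Anwend.* **16** 9–36

[5] Stellmacher K L 1955 Eine Klasse huyghenscher Differentialgleichungen und ihre Integration *Math. Ann.* **130** 219–33

[6] Berest Yu Yu and Veselov A P 1994 Huygens' principle and integrability *Russian Math. Surveys* **49**(6) 5–77;
Chalykh O A, Feigin M V and Veselov A P 1999 Multidimensional Baker–Akhiezer functions and Huygens' principle *Commun. Math. Phys.* **206** 533–66

[7] Helgason S 1992 Huygens' principle for wave equations on symmetric spaces *J. Funct. Anal.* **107** 279–88

[8] Czapor S R and McLenaghan R G 2016 An example of a non-trivial, non-self-adjoint Huygens differential equation in four independent variables *Z. Anal. Anwend.* **35** 199–210

[9] Günther P 1965 Ein Beispiel einer nichttrivialen Huygensschen Differentialgleichung mit vier unabhängigen Variablen *Arch. Rational Mech. Anal.* **18** 103–6

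[10] McLenaghan R G 1969 An explicit determination of the empty space-times on which the wave equation satisfies Huygens' principle *Proc. Camb. Phil. Soc.* **65** 139–55

[11] McLenaghan R G and Walton T F 1988 An explicit determination of the non-self-adjoint wave equations on curved space-time that satisfy Huygens' principle. Part I *Ann. Inst. Henri Poincaré, Phys. Théor.* **48** 267–80

[12] Friedlander F G 1975 *The Wave Equation on a Curved Space-time* (Cambridge: Cambridge University Press)

[13] Frittelli S, Kozameh C and Newman E T 1995 GR via characteristic surfaces *J. Math. Phys.* **36** 4984–5004;
Low R J 1998 Stable singularities of wave-fronts in general relativity (arXiv:gr-qc/0108012)

[14] Penrose R 1976 Any space-time has a plane wave as a limit *Differential Geometry and Relativity* ed M Cahen and M Flato (Dordrecht: Reidel) 271–5;
Holland J and Sparling G, Sachs equations and plane waves IV and V (arXiv:2503.12503, arXiv:2603.28206)

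[15] Ward R S 1987 Progressing waves in flat spacetime and in plane-wave spacetimes *Class. Quantum Grav.* **4** 775–8

[16] Hörmander L 1983 *The Analysis of Linear Partial Differential Operators I* (Berlin: Springer) section 7.7

[17] Fox D J F 2005 Contact projective structures *Indiana Univ. Math. J.* **54** 1547–98 (arXiv:math/0402332); summarised in section 2.3 of Fox D J F, Contact Schwarzian derivatives (arXiv:math/0405369)

[18] Yiu P Y H 1986 Quadratic forms between spheres and the non-existence of sums of squares formulae *Math. Proc. Camb. Phil. Soc.* **100** 493–504;
Timorin V 2005 Circles and quadratic maps between spheres *Geom. Dedicata* **115** 19–32

[19] Andreotti A 1963 Théorèmes de dépendance algébrique sur les espaces complexes pseudo-concaves *Bull. Soc. Math. France* **91** 1–38
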